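\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal equidistribution in 2D Coulomb gases]{Optimal equidistribution of charge and energy for ground states of 2D Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of the energy of $n$ planar Coulomb charges in a confining potential $V$, dilated so that neighboring points are at distance of order one. In every square of size $\ell$, wherever it lies with respect to the droplet, the number of points and the renormalized energy take their predicted values up to an error $O(\ell)$. Neither error can be improved, and no regularity of the boundary of the droplet is assumed. As a consequence, the minimal energy has an expansion with remainder $O(\sqrt n)$. We also show that the mean square discrepancy in discs is at most of the order of the perimeter. When the density is not constant, the energy estimate at scales $\ell>n^{1/6}$ requires $V\in C^4$ and uses an inequality from the recent computer-assisted proof that the triangular lattice is optimal. The other estimates are independent of that work.
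\end{abstract}

\maketitle

\section{Introduction}

The ground states of a two-dimensional Coulomb gas are the minimizers of
\[
w_n(x_1,\dots,x_n)=-\sum_{i\ne j}\log|x_i-x_j|+n\sum_{i=1}^nV(x_i),\qquad x_i\in\RR^2 .
\]
In potential theory they are called weighted Fekete sets \cite{ST}. Their empirical measures converge to the equilibrium measure $\mu_0$, whose support $\Sigma$ is the droplet. After a dilation by $\sqrt n$, one may ask how accurately $\mu_0$ predicts the number of points and the energy in a square of size $\ell$.

Rota Nodari and Serfaty \cite[Theorem 3]{RNS}, following \cite{ACO,AOC}, proved that as $n\to\infty$ the errors are $O(\ell)$ for the number of points and $o(\ell^2)$ for the energy. They assume that $\p\Sigma$ is $C^1$ and that the square stays at distance $n^{\beta/2}$ from the boundary of the dilated droplet, for some $\beta\in(0,1)$. This was extended to higher dimension in \cite{PRN}. Armstrong and Serfaty \cite[Theorem 4]{AS} lowered the required distance to $Cn^{1/4}$, and obtained energy errors of surface order for Neumann problems with constant background.

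Near the boundary, the best counting estimate we know of is due to Marceca and Romero \cite{MR}, who improved \cite{AR}. For real-analytic $V$ with a smooth connected droplet, and in the limit $n\to\infty$, their error is $O(\ell\sqrt{\log\ell}\,\log\log\ell)$. It is $O(\ell)$ at distance $C\log n$ from the boundary.

For the total energy, Sandier and Serfaty \cite{SS2} expanded $\min w_n$ up to $o(n)$. The coefficient of $n$ involves the minimum of their renormalized energy \cite{SS1}. A computer-assisted proof that the triangular lattice attains this minimum was given in 2026 by OpenAI \cite{OAI}, and a second one was announced by Muratov and Simon \cite{MS}. For the free energy at positive temperature, remainders $O(n^{1-\ep})$ appear in \cite{BBNY,Se}.

Here we remove the condition on the distance to the boundary, the logarithms and the regularity of $\p\Sigma$, and we bring the energy error down to $O(\ell)$. All the estimates hold for finite $n$.

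\subsection{The renormalized energy: definitions}

We always assume that
\begin{equation}\label{V}
V\in C^2(\RR^2),\qquad \tfrac12V(x)-\log|x|\to+\infty\quad\text{as }|x|\to\infty .
\end{equation}
Let $g=-\log|\cdot|$. The measure $\mu_0$ minimizes $I(\mu)=\iint g(x-y)\,d\mu\,d\mu+\int V\,d\mu$ among probability measures. Its support $\Sigma$ is compact and its density is $\frac1{4\pi}\Delta V\,\one_\Sigma$. For a suitable constant, the function $\zeta=g*\mu_0+\frac12V-\mathrm{const}$ is nonnegative, is locally $C^{1,1}$ and vanishes on $\Sigma$; see \cite{ST,HM,SS2}.

The dilated objects are
\[
L=\sqrt n,\qquad \Sigma'=L\Sigma,\qquad m(x)=\frac{\Delta V(x/L)}{4\pi},\qquad \mu=m\one_{\Sigma'},\qquad \Lambda_n=\{Lx_1,\dots,Lx_n\}.
\]
We write $\nu_\Lambda=\sum_{p\in\Lambda}\delta_p$ and set
\[
\nu_n=\nu_{\Lambda_n},\qquad h_n=g*(\nu_n-\mu),\qquad E_n=-\nabla h_n .
\]
For a field with $\di E=2\pi(\nu_\Lambda-\rho)$, the renormalized energy with weight $\chi$ is
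\[
W(E,\chi)=\lim_{\eta\to0}\Big(\frac12\int_{\RR^2\setminus\bigcup_{p\in\Lambda}B(p,\eta)}\chi|E|^2+\pi\log\eta\sum_{p\in\Lambda}\chi(p)\Big).
\]
The splitting formula \cite[Lemma 2.1]{SS2} states that for every configuration
\begin{equation}\label{split}
w_n=n^2I(\mu_0)-\frac n2\log n+2n\sum_i\zeta(x_i)+\frac1\pi W(E_n,\one_{\RR^2}).
\end{equation}

Let $\sigma(m)$ be the minimal renormalized energy per unit area at constant density $m$, denoted $\sigma_m^*$ in \cite{RNS}. By scaling,
\[
\sigma(m)=m\Big(\sigma(1)-\frac\pi2\log m\Big),\qquad\sigma(0)=0 .
\]
By \cite[Theorem 2]{SS2}, which we need only for quadratic $V$, minimizers satisfy
\begin{equation}\label{SS}
W(E_n,\one_{\RR^2})=\int\sigma(\mu(x))\,dx+o(n).
\end{equation}

We write $K_\ell(a)=a+[-\ell,\ell]^2$ and $K_\ell=K_\ell(0)$. For a square $K$, the symbol $\chi_K$ denotes any $2$-Lipschitz function with values in $[0,1]$ that vanishes outside $K$ and equals $1$ at distance at least $1$ from $K^c$. For a set $A$ we put
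\[
\p_tA=\{x:\dist(x,\p A)\le t\}.
\]
For fixed $t$, this set is covered by $C_t|\p_1A|$ unit squares.

\subsection{Main results on the charge}

\begin{thm}\label{th1}
Assume \eqref{V}, and let $M\ge\|\mu_0\|_{L^\infty}$. There is $C$, depending only on $M$, such that the following holds for every $n$ and every minimizer of $w_n$.
\begin{enumerate}
\item For all $x\in\RR^2\setminus\Lambda_n$, we have $|E_n(x)|\le C+1/\dist(x,\Lambda_n)$.
\item For every bounded Borel set $A$,
\[
|\nu_n(A)-\mu(A)|\le C|\p_1A| .
\]
In particular the error is $O(\ell)$ for every square or disc of size $\ell\ge1$.
\item For all $a\in\RR^2$ and $R\ge1$,
\[
\frac1{\pi R^2}\int_{B(a,R)}\big|\nu_n(B(x,R))-\mu(B(x,R))\big|^2\,dx\le CR .
\]
\end{enumerate}
\end{thm}

By item (3), the discrepancy of a typical disc is $O(\sqrt R)$. By Beck's theorem \cite{Be}, no stationary point process has a number variance of smaller order.

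\subsection{Main results on the energy}

\begin{thm}\label{th2}
Assume \eqref{V}, $V\in C^3$, and $\Delta V>0$ on $\Sigma$. There is $C$, depending only on $V$, such that for every $n$, every minimizer of $w_n$ and every $a\in\RR^2$, the estimate
\begin{equation}\label{main}
\Big|W(E_n,\chi_{K_\ell(a)})-\int_{K_\ell(a)}\sigma(\mu(x))\,dx\Big|\le C\ell
\end{equation}
holds
\begin{enumerate}
\item for $1\le\ell\le n^{1/6}$, and for all $\ell\ge1$ if $\Delta V$ is constant on $\Sigma$;
\item for all $\ell\ge1$ if $V\in C^4$.
\end{enumerate}
\end{thm}

Theorem \ref{th1}(2) and Theorem \ref{th2}(1) already contain \cite[Theorem 3(2)]{RNS}, where $n\to\infty$ at fixed $\ell$.

Theorem \ref{th2}(2) depends on the sector inequality of \cite{OAI}, which we state as Proposition \ref{sector}. That inequality comes from an unrefereed preprint and is proved by interval arithmetic, which we have not repeated. It is used only for Theorem \ref{th2}(2) and for the corresponding case of the next corollary.

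\begin{cor}\label{cor}
Let $V$ be as in Theorem \ref{th2}, with $\Delta V$ constant on $\Sigma$ or $V\in C^4$. Then
\[
\min w_n=n^2I(\mu_0)-\frac n2\log n+n\Big(\frac{\sigma(1)}\pi-\frac12\int\mu_0\log\mu_0\Big)+O(\sqrt n).
\]
\end{cor}

The order $\ell$ is optimal for both the charge and the energy.

\begin{thm}\label{th3}
Let $V(x)=|x|^2$. There is $c>0$ such that for all large $n$, every minimizer and every $\ell\in[2,cn^{1/4}]$, there are squares $K=K_\ell(a)$ and $K'=K_\ell(a')$ with
\[
\mu(K)-\nu_n(K)\ge c\ell,\qquad W(E_n,\chi_{K'})-\int_{K'}\sigma(\mu)\ge c\ell .
\]
\end{thm}

\subsection{Open questions and plan of the paper}

We do not know whether the remainder in Corollary \ref{cor} is asymptotic to a multiple of $\sqrt n$, or whether $C^3$ suffices in Theorem \ref{th2}(2). Nor do we know whether every disc far from $\p\Sigma'$ has discrepancy $o(R)$.

In Section \ref{s2} we bound the field pointwise by the maximum principle. This gives Theorem \ref{th1} and replaces the bootstrap on scales of \cite{RNS,AS}. In Section \ref{s3} we show that such fields can be glued at a cost proportional to the length of the interface, and we deduce Theorem \ref{th2}(1).

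At larger scales the density cannot be treated as constant. Section \ref{s4} proves the lower bound by adapting the Voronoi calibration of \cite{OAI} to a varying density. Section \ref{s5} proves the upper bound by constructing a polycrystal. Its grain boundaries lie on dyadic grids. Those of generation $k$ have total length of order $2^k\ell$ and mismatch of order $4^{-k}$, so their costs can be summed. Section \ref{s6} completes the proofs, and the appendix contains four technical lemmas.

\section{Pointwise bounds and proof of Theorem \ref{th1}}\label{s2}

From now on $\Lambda_n$ comes from a minimizer. In this section, constants depend only on $M$. For $p\in\Lambda_n$, let $h^p=h_n+\log|\cdot-p|$ be the potential of the other charges and the background, and let $\alpha_p=h^p(p)$. The first lemma is essentially known. It goes back to an argument of Lieb; see \cite[Section 5.1]{RNS} and \cite{LRY}.

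\begin{lem}\label{lieb}
\begin{enumerate}
\item $\Lambda_n$ minimizes $W(E_n,\one_{\RR^2})$ among all $n$-point subsets of $\RR^2$, and $h^p\ge\alpha_p$ on $\RR^2$ for every $p\in\Lambda_n$.
\item The unbounded component of $\RR^2\setminus\Sigma'$ contains no point of $\Lambda_n$. Every other component contains at most one.
\item If $q\in\Lambda_n$ and $\mu\le1/(\pi r^2)$ on $B=B(q,r)$, then $B\cap\Lambda_n=\{q\}$.
\end{enumerate}
\end{lem}

\begin{proof}
In any configuration, moving $p$ to $y$ changes $W$ by $2\pi(h^p(y)-h^p(p))$. The function $h^p$ is lower semicontinuous, is superharmonic outside $\Sigma'$ and tends to $+\infty$. Hence its minimum is attained on $\Sigma'$. Any configuration can therefore be moved into $\Sigma'$, one point at a time, without increasing $W$. Since $\zeta\ge0$ vanishes on $\Sigma$, item (1) follows from \eqref{split}.

If $p\notin\Sigma'$, the strong minimum principle makes $h^p$ constant on the component containing $p$. This gives (2).

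For (3), the function $\varphi=g*(\delta_q-\one_B/|B|)$ is positive in $B$ and zero on $\p B$. If $p\ne q$, then $h^p-\varphi$ is superharmonic in $B$ and at least $\alpha_p$ on $\p B$. So $p\in B$ would imply $\varphi(p)\le0$, which is false.
\end{proof}

Put $\eta=\min(1,\frac14(\pi M)^{-1/2})$. By item (3), the discs $B(p,2\eta)$ are disjoint. Define
\[
u=g*\Big(\sum_{p\in\Lambda_n}\frac{\one_{B(p,\eta)}}{\pi\eta^2}-\mu\Big).
\]
Then $|\Delta u|\le C$, $u$ tends to $0$ at infinity, and $u=h_n$ outside the discs $B(p,\eta)$. The next estimate is the basis of the paper. For related bounds on the potential of Riesz ground states, see \cite{Le}.

\begin{prop}\label{osc}
For all $x,y\in\RR^2$,
\[
|u(x)-u(y)|\le\log(1+|x-y|)+C,\qquad|\nabla u(x)|\le C .
\]
\end{prop}

\begin{proof}
We use Harnack's inequality in the following form: if $v\ge0$ and $|\Delta v|\le C$ in $B(x,2s)$, with $s\le1$, then $\max v\le C(1+\min v)$ on $\overline B(x,s)$.

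Applied to $h^p-\alpha_p$, which vanishes at $p$, it gives
\begin{equation}\label{near}
|u-\alpha_p|\le C\quad\text{on }\overline B(p,\eta).
\end{equation}
We also have
\begin{equation}\label{far}
\alpha_p\le u(y)+\log(1+|y-p|)+C\qquad\text{for all }p\in\Lambda_n,\ y\in\RR^2 .
\end{equation}
Outside the discs $B(q,\eta)$, this follows from $h^p\ge\alpha_p$. If $y$ lies in such a disc, we move it to the boundary of the disc and use \eqref{near}.

Fix $y$ and let $A=\max_{\overline B(y,1)}u$. Consider $v(x)=u(x)-\log|x-y|$ on $\{|x-y|\ge1\}$. On $\p B(y,1)$ we have $v\le A$. On the discs $\overline B(p,\eta)$ we have $v\le u(y)+C\le A+C$, by \eqref{near} and \eqref{far}. Elsewhere $v$ is subharmonic, because $\mu\ge0$, and $v\to-\infty$ at infinity. The maximum principle gives
\[
u(x)\le A+C+\log(1+|x-y|)\qquad\text{for all }x .
\]
Thus $A+C+\log3-u$ is nonnegative in $B(y,2)$, and its minimum on $\overline B(y,1)$ is $C+\log3$. Harnack's inequality gives $A-u(y)\le C$. This proves the first estimate, since $x$ and $y$ can be exchanged. The second follows from the interior gradient estimate for Poisson's equation.
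\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Item (1) follows from
\begin{equation}\label{decomp}
E_n=-\nabla u+\sum_p\Big(\frac{x-p}{|x-p|^2}-\frac{x-p}{\eta^2}\Big)\one_{B(p,\eta)} .
\end{equation}

For (2), let $\chi$ be a mollification of $\one_A$ at scale $1$, and let $\gamma$ be a Lipschitz function. Then $\chi-\one_A$ and $\nabla\chi$ vanish outside $\p_1A$, and
\[
2\pi\int\gamma\chi\,d(\nu_n-\mu)=-\int\nabla(\gamma\chi)\cdot E_n .
\]
The measures $\nu_n$, $\mu$ and $|E_n|\,dx$ give bounded mass to unit squares. Hence
\begin{equation}\label{linear}
\Big|\int_A\gamma\,d(\nu_n-\mu)\Big|\le C\|\gamma\|_\infty|\p_1A|+C\|\nabla\gamma\|_\infty\big(|A|+|\p_1A|\big),
\end{equation}
with norms taken on $A\cup\p_1A$. Item (2) is the case $\gamma=1$.

For (3), let $\chi$ be a smooth cutoff equal to $1$ on $B(a,3R)$, supported in $B(a,4R)$, with $|\nabla\chi|\le C/R$. Put $H=\chi\,(h_n-u(a))$. For almost every $x\in B(a,R)$, the discrepancy of $B(x,R)$ equals $-\frac1{2\pi}\Delta H*\one_{B(0,R)}(x)$. The Fourier transform of the disc satisfies $|\widehat{\one_{B(0,R)}}(\xi)|^2\le CR|\xi|^{-3}$. By Plancherel's theorem,
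\[
\|\Delta H*\one_{B(0,R)}\|_2^2\le CR\int|\xi||\widehat H|^2=C'R\int\frac{\|H(\cdot+y)-H\|_2^2}{|y|^3}\,dy .
\]
By Proposition \ref{osc}, the increments of $\chi\,(u-u(a))$ are at most $C\min(|y|,\log(2+|y|))$. The remainder $\chi\,(h_n-u)$ is a sum of $O(R^2)$ logarithmic singularities with disjoint supports. For $|y|\le1$, each of them has squared $L^2$ increment at most $C|y|^2\log(2/|y|)$. Therefore
\[
\|H(\cdot+y)-H\|_2^2\le CR^2\min(|y|^{3/2},|y|^{1/2}),
\]
and the last integral is at most $CR^2$.
\end{proof}

\section{Comparison of minimizers with other fields}\label{s3}

\subsection{Gluing}

Let $\sk(x)=(x/|x|^2-x)\one_{|x|<1}$, so that $\di\sk=2\pi(\delta_0-\frac1\pi\one_{B(0,1)})$. We say that $E$ is \emph{tame} in $\Omega$, with background $\rho$, if there is a set $\Lambda$ of points at mutual distance at least $c$ such that, in the interior of $\Omega$,
\[
\di E=2\pi(\nu_\Lambda-\rho)\qquad\text{and}\qquad\bar E:=E-\sum_{p\in\Lambda}\sk(\cdot-p)\ \text{ satisfies }|\bar E|\le C .
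\]
Then $\di\bar E=2\pi(\bar\nu_\Lambda-\rho)$, where $\bar\nu_\Lambda=\frac1\pi\sum_p\one_{B(p,1)}$. By \eqref{decomp}, $E_n$ is tame in $\RR^2$ with constants depending only on $M$.

The energy density
\[
e(E)=\frac12|E|^2-\frac12\sum_{p}\frac{\one_{B(p,1)}}{|x-p|^2}
\]
of a tame field has bounded $L^1$ norm on unit squares. Moreover,
\begin{equation}\label{We}
W(E,\chi)-\int\chi\,e(E)=\frac12\sum_p\int_{B(p,1)}\frac{\chi(x)-\chi(p)}{|x-p|^2}\,dx .
\end{equation}
Thus $W(E,\chi_K)=\int_Ke(E)+O(\ell)$ for $K=K_\ell(a)$. Likewise $W(E,\one_A)=\int_Ae(E)+O(|\p_1A|)$ if $\dist(\Lambda,\p A)\ge c$.

A \emph{$b$-polygon} is a finite union of closed squares of the grid $b\ZZ^2$, each component of which has connected complement. The next lemma is a version, for bounded fields, of the screening constructions of \cite{ACO,SS1,RNS,AS}.

\begin{lem}\label{glue}
Let $E^0$ be a translate of the field of a minimizer, for any potential satisfying \eqref{V} and any number of points. Suppose that its background $\rho$ satisfies $\rho\le C$ on $\RR^2$ and $\rho\ge c>0$ on a $b$-polygon $U$. Let $E^1$ be tame in $U$ with background $\rho$. If $b$ is large enough in terms of $c$, $C$ and the tameness constants, then
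\[
\int_Ue(E^0)\le\int_Ue(E^1)+C_b|\p_1U| .
\]
\end{lem}

\begin{proof}
Let $\Lambda^0,\Lambda^1$ be the two point sets, and let $\mathcal S$ be the family of squares of $U$ that touch $\p U$. The function $\chi=\min(1,\dist(\cdot,U^c)/b)$ equals $1$ on the other squares of $U$. Let $\Lambda^*$ consist of the points of $\Lambda^1$ in those other squares, together with $\Lambda^0\setminus U$. Define
\[
F=\chi\bar E^1+(1-\chi)\bar E^0,\qquad\varrho=\frac1{2\pi}\di F+\rho-\bar\nu_{\Lambda^*} .
\]
Expanding the divergence,
\[
\varrho=\chi\bar\nu_{\Lambda^1}+(1-\chi)\bar\nu_{\Lambda^0}-\bar\nu_{\Lambda^*}+\frac1{2\pi}\nabla\chi\cdot(\bar E^1-\bar E^0).
\]
So $\varrho$ is bounded independently of $b$ and is supported within distance $1$ of the squares of $\mathcal S$. Assigning each point to a nearest square, we write $\varrho=\sum_{Q\in\mathcal S}\varrho_Q$. Since $F$ is bounded and $\Lambda^*$ has no point inside $Q$, the divergence theorem gives $\int\varrho_Q\ge cb^2-Cb$. We take $b$ so large that this exceeds $10$.

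Let $U'$ be a component of $U$. We have
\[
\varrho=\frac1{2\pi}\di\big(\chi(\bar E^1-\bar E^0)\big)+\bar\nu_{\Lambda^0}-\bar\nu_{\Lambda^*},
\]
so $\sum_{Q\subset U'}\int\varrho_Q=\#(\Lambda^0\cap U')-\#(\Lambda^*\cap U')$ is an integer. Both $U'$ and its complement are connected, hence so is $\p U'$. The squares of $\mathcal S$ in $U'$ therefore form a connected graph of degree at most $8$, in which two squares are adjacent when they meet.

Lemma \ref{round} turns the masses $\int\varrho_Q$ into positive integers $n_Q$, by transfers of size less than $1$ between adjacent squares. Place $n_Q$ separated points in the middle of each $Q$, and call the resulting set $\Lambda^{**}$. Then $\varrho-\bar\nu_{\Lambda^{**}}$ is a sum over $Q$ of bounded functions of mean zero, each supported in the concentric square $3Q$. By Lemma \ref{div}, it equals $\di X$ for a bounded field $X$ supported in $\p_{3b}U$. The field
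\[
E=F-2\pi X+\sum_{p\in\Lambda^*\cup\Lambda^{**}}\sk(\cdot-p)
\]
is tame in $\RR^2$ with background $\rho$. Outside $\p_{4b}U$, its energy density is $e(E^1)$ in $U$ and $e(E^0)$ in $U^c$.

Since $E-E^0$ has compact support, the two fields have the same number of points. Let $h=g*(\nu_{\Lambda^*\cup\Lambda^{**}}-\rho)$. The field $E+\nabla h$ is bounded, divergence free and $O(|x|^{-2})$, so it is orthogonal to $\nabla h$. With Lemma \ref{lieb}(1), this gives
\[
W(E,\one_{\RR^2})\ge W(-\nabla h,\one_{\RR^2})\ge W(E^0,\one_{\RR^2}).
\]
Thus $\int e(E)\ge\int e(E^0)$, and the lemma follows.
\end{proof}

\subsection{Reduction to polygons inside the droplet}

From here on, $V$ is as in Theorem \ref{th2} and constants may depend on $V$.

\begin{lem}\label{reduce}
Let $K=K_\ell(a)$ with $\ell\ge1$.
\begin{enumerate}
\item We have $\int_{K\setminus\Sigma'}|e(E_n)|\le C\ell$ and $\int_{\RR^2\setminus\Sigma'}|e(E_n)|\le CL$.
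\item Suppose that $K$ meets $\Sigma'$ and that $\ell\le\ep L$, with $\ep$ small depending on $V$. Then $c\le m\le C$ on $K_{5\ell}(a)$. The union $U$ of the squares of the grid $b\ZZ^2$ contained in $K\cap\Sigma'$ is a $b$-polygon. The sets $\p_1U$ and $(K\cap\Sigma')\setminus U$ are covered by $C_b\ell$ unit squares.
\end{enumerate}
\end{lem}

\begin{proof}
Let $t(x)=\dist(x,\Sigma'\cup\Lambda_n)$. If $t(x)\ge2$, then $u=h_n$ is harmonic in $B(x,t/2)$, so Proposition \ref{osc} gives $|E_n(x)|\le C(\log t)/t$. By Lemmas \ref{lieb}(2) and \ref{free}, only boundedly many points lie outside $\Sigma'$, and
\[
|\{x\in K\setminus\Sigma':t(x)\le2^j\}|\le C2^j\ell .
\]
The first integral in (1) is thus at most $C\ell\sum_{j\ge1}j^22^{-j}$.

For a large $C_0$, the function $h_n$ is bounded and harmonic outside $B(0,C_0L)$, and its oscillation on the boundary circle is $O(\log2L)$. So the energy outside $B(0,2C_0L)$ is $O(\log^22L)$. This completes the proof of (1).

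In (2), the bounds on $m$ follow by continuity. The sets $\p U$ and $(K\cap\Sigma')\setminus U$ lie in $K\cap(\p_{2b}K\cup\p_{2b}\Sigma')$, so Lemma \ref{free} gives the covering.

Suppose finally that the complement of a component $U'$ of $U$ has a bounded component $O$. Then $O\subset K$, and $O$ contains the interior of a grid square adjacent to $U'$. This square is not contained in $\Sigma'$, since otherwise it would belong to $U'$. As $\p O\subset\Sigma'$, the set $O$ contains a whole component of $\RR^2\setminus\Sigma'$. For small $\ep$, this contradicts Lemma \ref{free}.
\end{proof}

A square with $\ell>\ep L$ can be cut into squares of size comparable to $\ep L$, of which only boundedly many meet $\Sigma'$. Also, \eqref{main} is immediate when $\ell$ or $n$ is bounded. By \eqref{We} and Lemma \ref{reduce}, it is therefore enough to prove
\begin{equation}\label{goal}
\Big|\int_Ue(E_n)-\int_U\sigma(m)\Big|\le C\ell\qquad\text{for }\ell_0\le\ell\le\ep L,
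\end{equation}
with $U$ as in Lemma \ref{reduce}(2). We are free to choose the constants $b$, $\ell_0$ and $\ep$.

\subsection{Proof of Theorem \ref{th2}(1)}

Let $m_*$ be the value of $m$ at a point of $K\cap\Sigma'$. There is a field $\xi$ with $\di\xi=2\pi(m_*-m)$ and $|\xi|\le C/\ell$ in $U$. If $\Delta V$ is constant on $\Sigma$, take $\xi=0$. If $\ell\le n^{1/6}=L^{1/3}$, integrate $2\pi(m_*-m)$ in the first variable, which gives $|\xi|\le C\ell^2/L\le C/\ell$.

Let $E_N^*$ be the field of an $N$-point minimizer for the potential $\pi m_*|x|^2$. Its background is $m_*\one_{B_N}$, where $B_N$ is a disc of area $N/m_*$. Suppose that $K+y\subset B_N$. We apply Lemma \ref{glue} to the pair $(E_n,\,E^*_N(\cdot+y)+\xi)$ and to the pair $(E_N^*(\cdot+y),\,E_n-\xi)$. Adding $\pm\xi$ changes the energy in $U$ by $O(\ell^2\|\xi\|_\infty)=O(\ell)$. Hence
\[
\Big|\int_Ue(E_n)-\int_{U+y}e(E_N^*)\Big|\le C\ell .
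\]
Now average over all such $y$ and let $N\to\infty$. The average of the second integral is $|U|\,|B_N|^{-1}\int_{B_N}e(E_N^*)+o(1)$. By \eqref{SS} and Lemma \ref{reduce}(1), it tends to $|U|\sigma(m_*)$. Since $|\sigma(m)-\sigma(m_*)|\le C/\ell$ on $U$, this proves \eqref{goal}. \qed

\section{Non-constant background: the lower bound}\label{s4}

Let $\Lambda_\triangle\subset\CC$ be the triangular lattice of covolume $1$. Let $E_\triangle$ be the gradient of a periodic function, with $\di E_\triangle=2\pi(\nu_{\Lambda_\triangle}-1)$, and let $W_\triangle$ be its renormalized energy per cell.

A \emph{sector} is a closed nondegenerate triangle $S$ with apex at $0$, whose base lies on a line at distance at least $1/(2\sqrt\pi)$ from $0$. We denote its angle at $0$ by $\theta_S$. The following statement collects, in our notation, the properties of the trial potential of \cite{OAI}; see Section 1.3 there. Another trial potential with the same structure is described in \cite[Section 3.2]{MS}.

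\begin{prop}[\cite{OAI}]\label{sector}
We have $\sigma(1)=W_\triangle$. There are constants $\kappa_0<0$, $\kappa_1$, $\kappa_2$ with $6\kappa_0+\kappa_1+2\pi\kappa_2=W_\triangle$, and a function $H_S$ on each sector $S$, with the following properties.
\begin{enumerate}
\item $H_S+\log|y|$ belongs to $H^1(S)\cap C(S)$ and vanishes at $0$.
\item On the base, $H_S(y)$ depends only on $|y|$. On a side $[0,v]$, it depends only on $|y|$ and $|v|$. These two functions are the same for all sectors.
\item We have
\[
-2\pi\int_SH_S-\lim_{\eta\to0}\Big(\frac12\int_{S\setminus B(0,\eta)}|\nabla H_S|^2+\frac{\theta_S}2\log\eta\Big)\ge\kappa_0+\kappa_1|S|+\kappa_2\theta_S .
\]
\end{enumerate}
\end{prop}

\begin{prop}\label{lower}
In the setting of \eqref{goal}, $\int_Ue(E_n)\ge\int_U\sigma(m)-C\ell$.
\end{prop}

The use of duality and of Euler's formula follows \cite{OAI}. The additional point is to rescale each Voronoi cell vertex by vertex, so that the traces still match when $m$ varies.

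\begin{proof}
By Theorem \ref{th1}(2), there is $R_0$ such that every disc of radius $R_0$ in $U$ contains a point of $\Lambda_n$. Let $\mathcal I=\Lambda_n\cap(U\setminus\p_{10R_0}U)$. The Voronoi cell $P$ of a point $p\in\mathcal I$ lies in $B(p,2R_0)$ and has a bounded number $k_p$ of sides. These cells cover $U\setminus\p_{11R_0}U$. Only $O(\ell)$ of their sides are not shared by two of them. In particular, by \eqref{We},
\begin{equation}\label{cells}
\int_Ue(E_n)=\sum_{p\in\mathcal I}W(E_n,\one_P)+O(\ell).
\end{equation}

\noindent\textbf{Step 1.} \emph{The model cell.} Put $s=\sqrt m+C_1/L$, with $C_1$ to be chosen. Fix $p\in\mathcal I$, take it as the origin, and write $m_p=m(p)$. Let $A$ be the map that sends each vertex $v$ of $P$ to $s(v)v$ and is linear on each triangle joining $0$ to a side. For a side $[v,v']$,
\[
(A-s(v))v=0,\qquad(A-s(v))(v'-v)=(s(v')-s(v))v'=O(|v'-v|/L).
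\]
The vectors $v$ and $(v'-v)/|v'-v|$ are bounded, and their determinant is bounded away from $0$. So $DA=s(p)\,\mathrm{Id}+O(1/L)$, with a constant independent of $C_1$.

By Lemma \ref{lieb}(3), the line through $[v,v']$ is at distance at least $(1-C/L)/(2\sqrt{\pi m_p})$ from $0$. If $C_1$ is large, the images of the triangles are therefore sectors. With $C_1$ now fixed,
\begin{equation}\label{DA}
DA=\sqrt{m_p}\,\mathrm{Id}+O(1/L).
\end{equation}
On the star-shaped polygon $\tilde P=A(P)$, the functions $H_S$ fit together into a function $\tilde H=G-\log|y|$, with $G\in H^1\cap C$ and $G(0)=0$. Summing Proposition \ref{sector}(3) over the sectors gives
\begin{equation}\label{J}
J_p:=-2\pi\int_{\tilde P}\tilde H-W(-\nabla\tilde H,\one_{\tilde P})\ge\sigma(1)+\kappa_0(k_p-6)+\kappa_1(|\tilde P|-1).
\end{equation}

\noindent\textbf{Step 2.} \emph{The trial function on $P$.} If $\p\tilde P=\{R(\theta)e^{i\theta}\}$, integration in polar coordinates gives
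\begin{equation}\label{polar}
W(-\nabla\tilde H,\one_{\tilde P})=\frac12\int_{\tilde P}|\nabla G|^2+\int_0^{2\pi}\Big(\frac12\log R(\theta)-G(R(\theta)e^{i\theta})+G(0)\Big)d\theta .
\end{equation}
On $\p\tilde P$, the function $G$ is a fixed continuous function of $|y|$, so $|G|\le C$ there. Integrating $\di(|G|y)$ gives $\|G\|_{L^1}\le C+C\|\nabla G\|_{L^2}$. As $J_p\ge-C$, we conclude that $\|\nabla G\|_{L^2}+\|G\|_{L^1}\le C$.

Fix a smooth cutoff $\psi$, equal to $1$ near $0$ and supported in a disc $B(0,c)\subset P$. Set
\[
H(x)=\tilde H(Ax)+\psi(x)\log\frac{|Ax|}{\sqrt{m_p}\,|x|}.
\]
By \eqref{DA}, the function $H+\log|x|$ equals $G\circ A-\frac12\log m_p$ plus a term that vanishes near $0$ and is $O(1/L)$ in $W^{1,\infty}$. Comparing \eqref{polar} with the same formula for $H$, we find
\[
W(-\nabla H,\one_P)=W(-\nabla\tilde H,\one_{\tilde P})-\frac\pi2\log m_p+O(1/L).
\]
Similarly $\int_PmH=\int_{\tilde P}\tilde H+O(1/L)$ and $\mu(P)=|\tilde P|+O(1/L)$.

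Expand $\frac12\int_{P\setminus B(0,\eta)}|E_n+\nabla H|^2\ge0$, integrate the cross term by parts, and let $\eta\to0$. Writing $\mathbf n$ for the outer normal, we obtain
\begin{align*}
W(E_n,\one_P)+\int_{\p P}H\,E_n\cdot\mathbf n&\ge-W(-\nabla H,\one_P)-2\pi\int_PmH-\pi\log m_p\\
&=J_p-\frac\pi2\log m_p+O(1/L).
\end{align*}

\noindent\textbf{Step 3.} \emph{Summation.} Let $x=(1-t)v+tv'$ lie on the side shared by the cells of $p$ and $q$. The value of $H$ at $x$, computed from $p$, depends only on
\[
|(1-t)s(v)(v-p)+ts(v')(v'-p)| .
\]
Reflection in the side shows that this length is unchanged when $p$ is replaced by $q$. So the boundary terms cancel on shared sides, and the other sides contribute $O(\ell)$.

The adjacency graph of the cells is simple and planar, so it has at most $3\#\mathcal I$ edges. Hence $\sum_p(k_p-6)\le C\ell$. Also $\#\mathcal I/L\le C\ell$. Since $\kappa_0<0$, \eqref{cells} and \eqref{J} give
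\[
\int_Ue(E_n)\ge\int_U\sigma(m)+\int_U\Big(\sigma(1)-\kappa_1-\frac\pi2\log m\Big)d(\nu_n-\mu)-C\ell .
\]
By \eqref{linear}, the second integral is $O(\ell+\ell^2/L)=O(\ell)$.
\end{proof}

\section{Non-constant background: the upper bound}\label{s5}

This section does not use Proposition \ref{sector}.

\begin{prop}\label{upper}
Given $0<c_0\le C_0$, there are $\delta,\ell_0,C>0$ with the following property. Let $\ell\ge\ell_0$, and let $m\in C^2(\RR^2)$ be constant outside $K_{5\ell}$, with
\[
c_0\le m\le C_0,\qquad\ell|\nabla m|+\ell^2|\nabla^2m|\le\delta .
\]
Then there is a field $E$ with background $m$, tame in $K_\ell$ with constants depending only on $c_0$ and $C_0$, such that for every Borel set $U\subset K_\ell$,
\[
\int_Ue(E)\le\int_Um\Big(W_\triangle-\frac\pi2\log m\Big)+C\big(\ell+|\p_1U|\big).
\]
\end{prop}

A conformal image of the lattice can have density $m$ only if $\log m$ is harmonic. We concentrate the obstruction near a hierarchy of grids, in the spirit of Alberti's Lusin theorem for gradients \cite{Al}. We then resolve it into dislocations, as in a low-angle grain boundary \cite{RS,LL}.

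\begin{proof}
We shall choose a large core radius $r_0$, then a small $\delta\le1$, then a large $\ell_0\ge1/\delta$. In Steps 1--4, the constants depend on none of these.

\smallskip\noindent\textbf{Step 1.} \emph{The orientation of the crystal.} Put $s_k=2^{3-k}\ell$ and $d_k=4^k/\delta$, so that $\delta/\ell^2=64/(d_ks_k^2)$. Let $N$ be the largest $k$ with $4d_k\le s_k$. Then $4d_N\le s_N<32d_N$. Let $\mathcal D_k$ be the family of dyadic subsquares of $K_{4\ell}$ of side $s_k$, and let $\Gamma_k$ be the union of their boundaries. The function
\[
\sd(x)=\min_{0\le k\le N}\big(d_k+\dist(x,\Gamma_k)\big)
\]
is $1$-Lipschitz, and $1/\delta\le\sd\le\min(17d_N,8\ell)$ on $K_{4\ell}$. It will be the local spacing of the dislocations.

Let $\phi$ be a radial mollification of $\frac12\log m$ at scale $d_N$. Then $|\nabla\phi|\le C/\ell$, $|\nabla^2\phi|\le C\delta/\ell^2$, and
\begin{equation}\label{moll}
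|\nabla^j(\phi-\tfrac12\log m)|\le Cd_N^{-1-j}\quad(j\le2),\qquad|\nabla^j\phi|\le C_jd_N^{-1-j}\quad(j\ge2).
\end{equation}
Put $\ba=\nabla^\perp\phi=(-\p_2\phi,\p_1\phi)$. For $Q\in\mathcal D_k$ with center $x_Q$ and parent $Q'$, let $\ba_Q=\ba(x_Q)-\ba(x_{Q'})$. Then $|\ba_Q|\le C/(d_ks_k)$. Choose $\chi_Q$ smooth, supported in the interior of $Q$, equal to $1$ at distance at least $d_k$ from $Q^c$, with $|\nabla^j\chi_Q|\le C_jd_k^{-j}$. Define
\[
\theta(x)=\ba(0)\cdot x+\sum_{k=1}^N\sum_{Q\in\mathcal D_k}\chi_Q(x)\,\ba_Q\cdot(x-x_Q).
\]
Let $Q_k\in\mathcal D_k$ be the square containing $x$. By telescoping,
\[
\nabla\theta-\ba=\ba(x_{Q_N})-\ba+\sum_{k=1}^N\nabla\big[(\chi_{Q_k}-1)\,\ba_{Q_k}\cdot(x-x_{Q_k})\big].
\]
The derivatives of order $j$ of the $k$th term are $O(d_k^{-2-j})$, and this term vanishes unless $\sd(x)\le2d_k$. Those of $\ba(x_{Q_N})-\ba$ are $O(d_N^{-2-j})$. Summing a geometric series gives $|\nabla^j(\nabla\theta-\ba)|\le C_j\sd^{-2-j}$.

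Set $w=\phi+i\theta$, and consider the complex $1$-form $\beta=e^w(dx_1+i\,dx_2)$. We have $d\beta=\Theta\,dx_1\wedge dx_2$, where
\[
\Theta=-e^w\big((\p_1\theta-\ba_1)+i(\p_2\theta-\ba_2)\big).
\]
Thus, on $K_{4\ell}$,
\begin{equation}\label{curl}
|\nabla w|\le C(\ell^{-1}+\sd^{-2}),\qquad|\nabla^je^w|\le C_j\sd^{-j},\qquad|\nabla^j\Theta|\le C_j\sd^{-2-j}.
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The dislocations.} Let $Z\subset K_{3\ell}$ be a maximal set that contains a corner $z_0$ and satisfies $|z-z'|\ge\frac1{100}\max(\sd(z),\sd(z'))$ for $z\ne z'$. The discs $B(z,\sd(z)/99)$ cover $K_{3\ell}$. Put $B_z=B(z,\sd(z)/50)$ and $B_z^*=B(z,\sd(z)/8)$. The discs $B_z^*$ lie in $K_{4\ell}$ and have bounded overlap, and each contains boundedly many points of $Z$.

Choose $\psi_z\in C_c^\infty(B_z)$ with $\sum\psi_z=1$ on $K_{3\ell}$ and $|\nabla^j\psi_z|\le C_j\sd(z)^{-j}$. By \eqref{curl}, the numbers $c_z=\int\psi_z\Theta$ are bounded. The intersection graph of the discs $B_z$ is connected. Apply Lemma \ref{round} to it, with root $z_0$ and lattice $\Lambda_\triangle$. We obtain bounded numbers $t_z$ such that
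\[
\sum_z\psi_z\Theta-\sum_zb_z\delta_z=\sum_z\big(\psi_z\Theta-c_z\delta_z+t_z(\delta_z-\delta_{z'})\big),\qquad b_z\in\Lambda_\triangle\ \text{ for }z\ne z_0 .
\]
Here $z'$ is the parent of $z$, and $t_{z_0}=0$.

Each term on the right has mass zero. Replace its Dirac masses by smooth radial bumps of radius $\sd(z)/100$. Each difference is the divergence of a radial field supported in the disc of the bump. Lemma \ref{div} applies to the smooth remainder and produces a field supported in $B_z^*$. Rotating all these fields by a right angle and adding them, we get a complex $1$-form $\gamma$, smooth outside $Z$, with
\begin{equation}\label{gamma}
d(\beta-\gamma)=\sum_zb_z\delta_z\ \text{ inside }K_{3\ell},\qquad|\nabla^j\gamma|\le C_j\dist(\cdot,Z)^{-1-j}.
\end{equation}
The periods of $\beta-\gamma$ lie in $\Lambda_\triangle$. Hence $\beta-\gamma=d\Psi$ for a smooth map
\[
\Psi:\operatorname{int}K_{3\ell}\setminus Z\to\CC/\Lambda_\triangle .
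\]

\smallskip\noindent\textbf{Step 3.} \emph{The dislocations are sparse.} Let $r=r_0+\dist(\cdot,Z)$, with $r_0\ge2$. We claim that
\begin{equation}\label{morrey}
\int_{B(x,t)\cap K_{3\ell}}r^{-7/4}\le Ct\qquad\text{for all }x\in\RR^2,\ t>0 .
\end{equation}
The set $\{\sd<4d_k\}$ lies within distance $4d_k$ of $\Gamma_k$, which consists of $O(2^k)$ segments. Its area in $B(x,t)$ is thus at most $C2^kd_kt$. The area of $B(x,t)\cap K_{4\ell}$ is at most $C\ell t\le C2^Nd_Nt$. Therefore
\[
\int_{B(x,t)\cap K_{4\ell}}\sd^{-7/4}\le Ct\sum_k2^kd_k^{-3/4}\le Ct\sum_k2^{-k/2}\le Ct .
\]
In particular $\#Z\le C\int_{K_{4\ell}}\sd^{-2}\le C\ell$.

On $B_z$ we have $r^{-7/4}\le\sum_{z'\in Z\cap B_z^*}(1+|\cdot-z'|)^{-7/4}$, so $\int_{B_z}r^{-7/4}\le C\int_{B_z}\sd^{-7/4}$. Among the discs $B_z$ that meet $B(x,t)$, those with $\sd(z)\le t$ lie in $B(x,2t)$ and contribute $O(t)$ in total. The others have $\sd(z)$ comparable to $\sd(x)+t$, so there are boundedly many of them. Each contributes at most $C\min(t^2,t^{1/4})\le Ct$. This proves \eqref{morrey}.

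\smallskip\noindent\textbf{Step 4.} \emph{A field with smeared charges.} For an orientation-preserving local diffeomorphism $\Psi$ and a field $Y$, put
\[
\Psi^*Y=\det D\Psi\,(D\Psi)^{-1}\,Y\circ\Psi,\qquad\text{so that}\quad\di\Psi^*Y=\det D\Psi\,(\di Y)\circ\Psi .
\]
We also have $\Psi^*\nabla^\perp F=\nabla^\perp(F\circ\Psi)$. For a diffeomorphism $\Phi$, write $\Phi_*=(\Phi^{-1})^*$.

Let $\HH$ be the Voronoi hexagon of $\Lambda_\triangle$ at $0$. Fix a smooth radial nonincreasing function $\psi$, equal to $1$ near $0$ and supported inside $\HH$. On $\HH$ we write
\[
E_\triangle=Y+\psi\frac y{|y|^2}.
\]
The field $Y$ is smooth and periodic, and $\di Y=2\pi(\omega-1)$, where $\omega\ge0$ has mass $1$ in $\HH$.

Take $\delta$ so small that the points of $Z$ are at least $100r_0$ apart. Where $\dist(\cdot,Z)\ge r_0$, \eqref{curl} and \eqref{gamma} give
\begin{equation}\label{Psi}
|D\Psi-e^w|\le C/r,\qquad|D^2\Psi|\le C(\ell^{-1}+r^{-2}),
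\end{equation}
with $e^w$ acting by complex multiplication. For large $r_0$, the lifts of $\Psi$ are therefore $C^1$-close to similarities on discs of fixed radius in this region.

Let $\mathcal P$ be the set of $p\in\Psi^{-1}(0)\cap K_{7\ell/4}$ with $\dist(p,Z)\ge3r_0$. For each such $p$, the map $\Psi$ has a local inverse $\Phi_p^0$ on $\HH$ with $\Phi_p^0(0)=p$. The cells $\Phi_p^0(\HH)$ have bounded diameters. Their interiors are disjoint, by uniqueness of lifts. They cover the part of $K_{3\ell/2}$ at distance at least $4r_0$ from $Z$. Let $\omega_p$ be the image of the measure $\omega$ under $\Phi^0_p$.

Let $\chi$ be a smooth cutoff at scale $r_0$, equal to $0$ within distance $r_0$ of $Z$ and to $1$ at distance at least $2r_0$. Let $\chi_0$ be a smooth cutoff at scale $\ell$, equal to $1$ on $K_{2\ell}$ and supported in $K_{5\ell/2}$. For $z\in Z\cap K_{7\ell/4}$, let $\varphi_z$ be a smooth probability density at scale $r_0$ on $B(z,r_0)$, and let $\lambda_z\in[0,1)$. Put
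\[
Y^0=\chi\,\Psi^*Y,\qquad f=\chi_0\chi\,(\det D\Psi-m)+\sum_z\lambda_z\varphi_z .
\]
Then, in $K_{3\ell/2}$,
\begin{equation}\label{Y0}
\di Y^0=2\pi\Big(\sum_p\omega_p+\sum_z\varrho_z-m-f\Big),
\end{equation}
where $\varrho_z$ is the restriction to $B(z,4r_0)$ of
\[
(1-\chi)m+\lambda_z\varphi_z+\Big(\chi\det D\Psi\;\omega\circ\Psi-\sum_p\omega_p\Big)+\frac1{2\pi}\nabla\chi\cdot\Psi^*Y .
\]
The first three terms are nonnegative, so $\int\varrho_z\ge\pi c_0r_0^2-Cr_0>0$ for large $r_0$. We choose $\lambda_z$ so that $n_z=\int\varrho_z$ is an integer.

By \eqref{moll}, \eqref{curl} and \eqref{gamma}, and for large $r_0$,
\begin{equation}\label{f}
|\nabla^jf|\le Cr^{-1-j}\quad(j\le2),\qquad|f|\le c_0/2,\qquad\operatorname{supp}f\subset K_{5\ell/2}.
\end{equation}
We now fix $r_0$ and $\delta$.

\smallskip\noindent\textbf{Step 5.} \emph{Correction of the background.} Let $[F]_q$ denote the $L^q$ norm of $x\mapsto\sup_{B(x,1)}|F|$. Lemma \ref{transport} provides a uniformly bi-Lipschitz $C^2$ diffeomorphism $T$ of $\RR^2$ with
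\begin{equation}\label{T}
(m\circ T)\det DT=m+f,\qquad|T-\mathrm{id}|\le C\sqrt\ell,\qquad[DT-\mathrm{Id}]_2^2+[D^2T]_1\le C\ell .
\end{equation}
For large $\ell_0$, we have $K_\ell\subset T(K_{3\ell/2})$. There, the bounded field $T_*Y^0$ satisfies \eqref{Y0} with $m+f$ replaced by $m$, and with $\omega_p$, $\varrho_z$ replaced by their images under $T$.

Put $\Phi_p=T\circ\Phi^0_p$. Then $(m\circ\Phi_p)\det D\Phi_p=1$, and $T_*Y^0=(\Phi_p)_*Y$ on $\Phi_p(\HH)$. With $\p$ and $\bar\p$ the complex derivatives, set
\[
\ep_p=\|D^2\Phi_p\|_{L^\infty(\HH)}+|\bar\p\Phi_p(0)|^2 .
\]
By \eqref{Psi}, \eqref{T} and \eqref{morrey},
\begin{equation}\label{eps}
\sum_p\ep_p\le C\Big([D^2T]_1+[DT-\mathrm{Id}]_2^2+\int_{K_{3\ell}}(\ell^{-1}+r^{-2})\Big)\le C\ell .
\end{equation}

Call $p$ \emph{good} if $\ep_p$ is below a small constant, and \emph{bad} otherwise. There are $O(\ell)$ bad points. For each bad $p$, we replace the image of $\omega_p$ by a Dirac mass at $T(p)$. For each $z$, we replace the image of $\varrho_z$ by $n_z$ separated Dirac masses in $T(B(z,r_0))$. To do so, we add to $T_*Y^0$ translates of $\sk$ and bounded fields given by Lemma \ref{div}. These corrections are supported in a set $\mathcal B$ covered by $O(\ell)$ unit squares.

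\smallskip\noindent\textbf{Step 6.} \emph{The good cells.} Let $p$ be good. Write $\Phi=\Phi_p$ and translate so that $\Phi(0)=0$. With $\alpha=\p\Phi(0)$, the map $\Phi/\alpha$ is $C^1$-close to the identity, so $\vartheta(y)=\arg(\Phi(y)/(\alpha y))$ is well defined. Put $Y_\Phi=Y-\vartheta\nabla^\perp\psi$. On $\Phi(\HH)$ we replace $\Phi_*Y$ by
\[
\Phi_*\big(E_\triangle-\nabla^\perp(\psi\vartheta)\big)=\Phi_*Y_\Phi+(\psi\circ\Phi^{-1})\frac x{|x|^2}.
\]
The equality follows from $x/|x|^2=-\nabla^\perp\arg x$. The left side shows that the divergence is $2\pi(\delta_0-m)$. The right side shows that the field differs from $x/|x|^2$ by a bounded term, and that nothing changes near the boundary of the cell. This completes the definition of a tame field $E$.

By a change of variables, and an integration by parts in the singular term, the renormalized energy of the above field on $\Phi(\HH)$ is
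\[
\mathcal W(\Phi)=\int_\HH\Big[\frac{|D\Phi\,Y_\Phi|^2}{2\det D\Phi}+\psi\,\frac{\Phi\cdot D\Phi\,Y_\Phi}{|\Phi|^2}-\frac12\log|\Phi|\;\nabla(\psi^2)\cdot\Big(\frac y{|y|^2}-\nabla^\perp\vartheta\Big)\Big]dy .
\]
We have $\mathcal W(\Phi)=\mathcal W(\Phi/\alpha)+\pi\log|\alpha|$ and $\mathcal W(\mathrm{id})=W_\triangle$. Near the identity, the integrand is a smooth function of $(\Phi(y)/y,D\Phi(y))$, with derivatives $O(1/|y|)$. Hence $\mathcal W$ is Lipschitz there for the $C^1$ norm, and $\kappa\mapsto\mathcal W(y+\kappa\bar y)$ is smooth near $0\in\CC$.

By the sixfold symmetry of the lattice, this last function is invariant under $\kappa\mapsto e^{2\pi i/3}\kappa$. Its gradient at $0$ therefore vanishes. For $\kappa=\bar\p\Phi(0)/\alpha$, we have $|\kappa|^2\le C\ep_p$, and $\Phi/\alpha$ is within $C\ep_p$ of $y+\kappa\bar y$ in $C^1$. Also $|\alpha|^2(1-|\kappa|^2)=1/m(T(p))$. Thus
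\[
\mathcal W(\Phi)=W_\triangle-\frac\pi2\log m(T(p))+O(\ep_p)=\int_{\Phi_p(\HH)}m\Big(W_\triangle-\frac\pi2\log m\Big)+O(\ep_p+\ell^{-1}),
\]
because $m$ has mass $1$ on the cell.

Sum this over the good cells contained in $U\setminus\mathcal B$. The rest of $U$, and the boundary of the union of these cells, are covered by $O(\ell+|\p_1U|)$ unit squares. The proposition follows from \eqref{eps} and \eqref{We}.
\end{proof}

\section{End of the proofs}\label{s6}

\begin{proof}[Proof of Theorem \ref{th2}(2)]
The lower bound in \eqref{goal} is Proposition \ref{lower}. For the upper bound, multiply $m-m(a)$ by a smooth cutoff at scale $\ell$, equal to $1$ on $K_{2\ell}(a)$ and to $0$ outside $K_{5\ell}(a)$. Since $V\in C^4$ and $\ell\le\ep L$, the modified density satisfies $\ell|\nabla m|+\ell^2|\nabla^2m|\le C\ep$. For small $\ep$, Proposition \ref{upper} applies. We use its field as $E^1$ in Lemma \ref{glue}, and recall that $W_\triangle=\sigma(1)$.
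\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{th2} to a square of size $CL$ containing $\Sigma'$. With Lemma \ref{reduce}(1), this gives $W(E_n,\one_{\RR^2})=n\int\sigma(\mu_0)+O(L)$. Insert this into \eqref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Here $m=1/\pi$ and $\Lambda_n\subset\Sigma'=\overline B(0,L)$. We claim that there is $c_1>0$ such that, for large $n$,
\begin{equation}\label{edge}
\Lambda_n\subset B(0,L-c_1),\qquad\int_{B(y,1/2)}|E_n|^2\ge c_1\quad\text{whenever }L+1\le|y|\le L+3 .
\end{equation}

If not, take a sequence of counterexamples with $n\to\infty$ and $c_1\to0$. Move the point of $\p\Sigma'$ nearest to the offending point to the origin, with outer normal $(0,1)$. By Proposition \ref{osc}, a subsequence of $h_n-u(0)$ converges to a function $h$ with
\[
-\Delta h=2\pi\nu_\Lambda-2\cdot\one_{\{x_2<0\}} .
\]
The set $\Lambda\subset\{x_2\le0\}$ is separated, and it is infinite by Theorem \ref{th1}(2).

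If the second assertion fails, then $v=h$ is constant in $\{x_2>0\}$. If the first fails, then $0\in\Lambda$, and $v=h+\log|x|$ is $C^1$ near $0$. By Lemma \ref{lieb}(1), it has a global minimum at $0$. By Hopf's lemma, $v$ is again constant in $\{x_2>0\}$.

In both cases, $v-\min(x_2,0)^2$ is harmonic on the connected set $\RR^2\setminus\Lambda$ and constant on a half-plane. It is therefore constant. This is impossible, since it has logarithmic poles. So \eqref{edge} holds.

Now let $2\le\ell\le c\sqrt L$, with $c$ small. Let $K$ be the square whose lower side is centered at $(0,L-c_1/2)$. It contains no point of $\Lambda_n$, while $K\cap\Sigma'$ contains a rectangle with sides $2\ell$ and $c_1/4$.

Let $K'$ be the square whose lower side is centered at $(0,L)$. It contains no point of $\Lambda_n$, and $\int_{K'}\sigma(\mu)=0$. We have $\chi_{K'}=1$ on the disjoint discs $B((j,L+2),1/2)$, for integers $|j|\le\ell-2$. By \eqref{edge}, $W(E_n,\chi_{K'})\ge c\ell$.
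\end{proof}

\appendix
\section{Technical results}

\begin{lem}\label{div}
Let $f$ be bounded, of mean zero and supported in a square of side $t$. Then $f=\di X$, where $X$ is supported in the same square and $|X|\le Ct\|f\|_\infty$. If $f$ is smooth and $|\nabla^jf|\le At^{-j}$ for $j\le J$, then $|\nabla^jX|\le C_JAt^{1-j}$ for $j\le J$.
\end{lem}

\begin{proof}
Let $\varphi$ be a smooth probability density at scale $t$ on the horizontal side, and let $F(x_2)=\int f(s,x_2)\,ds$. Take
\[
X_1=\int_{-\infty}^{x_1}\big(f(s,x_2)-\varphi(s)F(x_2)\big)ds,\qquad X_2=\varphi(x_1)\int_{-\infty}^{x_2}F .\qedhere
\]
\end{proof}

\begin{lem}\label{round}
Let $\Gamma$ be $\ZZ\subset\RR$ or a lattice in $\CC$, with a fixed bounded fundamental domain. Suppose that each vertex of a finite connected rooted graph holds a number, and fix a spanning tree. Each vertex other than the root can pass an element of the fundamental domain to its parent, so that all these vertices end up holding elements of $\Gamma$. If the total is in $\Gamma$, so is the final value at the root.
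\end{lem}

\begin{proof}
Treat the vertices from the leaves to the root. Each one passes on its current value modulo $\Gamma$.
\end{proof}

The next lemma is a classical estimate for the obstacle problem \cite{Ca}. We include the argument because the right-hand side here is not constant.

\begin{lem}\label{free}
Let $V$ be as in Theorem \ref{th2}. Every component of $\RR^2\setminus\Sigma'$ contains a disc of radius $cL$, so there are boundedly many components. Moreover, $|\p_t\Sigma'\cap K_\ell(a)|\le Ct\ell$ for all $a$ and all $t,\ell>0$.
\end{lem}

\begin{proof}
By scaling we may take $L=1$. Choose $\ep_1\le1$ such that $\Delta V\ge c$ within distance $\ep_1$ of $\Sigma$. We have $\Delta\zeta=\frac12\Delta V$ outside $\Sigma$, and $\zeta=|\nabla\zeta|=0$ on $\Sigma$. Since $\zeta\ge0$, the maximum principle shows that no component of $\Sigma^c$ stays within distance $\ep_1$ of $\Sigma$. This proves the first assertion.

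For the second, by compactness of $\p\Sigma$ it suffices to bound $|\p_t\Sigma\cap B_R|$ for discs $B_R$ centered on $\p\Sigma$, with $t\le R\le\ep_1/10$. The function $v=\p_j\zeta$ is locally Lipschitz, and $\Delta v$ is locally bounded where $v\ne0$. Let $\psi$ be a cutoff at scale $R$, equal to $1$ on $B_{3R}$. Test $\Delta v$ against $\psi\operatorname{sgn}(v)\min((|v|-\ep)_+,s)$ and let $\ep\to0$. This gives $\int_{B_{3R}\cap\{|v|<s\}}|\nabla v|^2\le CsR$. Since $|\nabla^2\zeta|\ge c$ on $B_{3R}\setminus\Sigma$,
\[
|\{x\in B_{3R}\setminus\Sigma:|\nabla\zeta(x)|<s\}|\le CsR .
\]

Let $x\in\p\Sigma$, and let $x'\notin\Sigma$ be close to $x$. The maximum principle for $\zeta-c|\cdot-x'|^2$ in $B(x',t/4)\setminus\Sigma$ gives $\sup_{B(x,t/2)}\zeta\ge ct^2$. As $|\nabla\zeta|\le Ct$ on $B(x,t)$, it follows that $|B(x,t)\setminus\Sigma|\ge ct^2$. Taking $s=2Ct$ above, we see that a $2t$-separated subset of $\p\Sigma\cap B_{2R}$ has $O(R/t)$ elements. The bound follows.
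\end{proof}

The last lemma uses Moser's method \cite{Mo} along the heat flow, as in \cite{KM}.

\begin{lem}\label{transport}
Let $m$ be as in Proposition \ref{upper}. Let $r\ge2$ be $1$-Lipschitz and satisfy \eqref{morrey}, and let $f\in C^2$ satisfy \eqref{f}. Then there is a $C^2$ diffeomorphism $T$ of $\RR^2$ that satisfies \eqref{T} and $|DT|+|DT^{-1}|\le C$.
\end{lem}

\begin{proof}
The norms $[\,\cdot\,]_q$ satisfy H\"older's inequality and $[k*F]_q\le\|k\|_1[F]_q$. They change by a bounded factor under uniformly bi-Lipschitz changes of variables.

Let $f_\tau=e^{\tau\Delta}f$ and $t=\sqrt\tau$. By \eqref{morrey} and H\"older's inequality, $\int_{B(x,s)}|f|\le C\min(s,\ell)^{10/7}$. Also $[f_\tau]_{7/4}^{7/4}\le C\ell$. We claim that, for $j\le2$,
\[
\|\nabla^jf_\tau\|_\infty\le\frac{C(1+t)^{-j-4/7}}{1+t/\ell},\qquad[\nabla^jf_\tau]_2\le C\sqrt\ell\,(1+t)^{-j-1/14}.
\]
For $j=0$, the first bound follows from the estimate on discs, and the second follows by interpolation. For $j=1,2$, put the derivatives on $f$ when $t\le1$. When $t\ge1$, put them on the kernel in $f_\tau=e^{\tau\Delta/2}f_{\tau/2}$. One more derivative on this kernel gives $\|\nabla^3f_\tau\|_\infty\le Ct^{-1}(1+t)^{-2}$.

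Next, split $f$, by a smooth cutoff at scale $t$, into parts supported in $\{r\le3t\}$ and $\{r\ge t\}$. Put three derivatives on the heat kernel for the first part, and one for the second. This gives
\[
[\nabla^3f_\tau]_1\le C\int_{K_{3\ell}}\min(t^{-3}r^{-1},t^{-1}r^{-3})\,dx .
\]
Since $d\tau=2t\,dt$, we obtain
\[
\int_0^\infty[\nabla^3f_\tau]_1\,d\tau\le C\int_{K_{3\ell}}r^{-2}\le C\ell,\qquad\int_0^\infty\|\nabla f_\tau\|_\infty\,d\tau\le C\ell^{3/7}.
\]

Let $v_\tau=-\nabla f_\tau/(m+f_\tau)$. The denominator is at least $c_0/2$, so
\begin{align*}
|Dv_\tau|&\le C\big(|\nabla^2f_\tau|+|\nabla f_\tau|^2+|\nabla f_\tau||\nabla m|\big),\\
|D^2v_\tau|&\le C|\nabla^3f_\tau|+C\big(|\nabla^2f_\tau|+|\nabla f_\tau|^2\big)\big(|\nabla f_\tau|+|\nabla m|\big)\\
&\qquad+C|\nabla f_\tau|\big(|\nabla m|^2+|\nabla^2m|\big).
\end{align*}
The hypotheses on $m$ give $\|\nabla^jm\|_\infty\le\ell^{-j}$ for $j=1,2$, and $[\nabla m]_2+[\nabla^2m]_1\le C$. By H\"older's inequality and the bounds above,
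\begin{gather*}
\int_0^\infty\big(\|Dv_\tau\|_\infty+\|D^2v_\tau\|_\infty\big)d\tau\le C,\qquad\int_0^\infty[D^2v_\tau]_1\,d\tau\le C\ell,\\
\int_0^\infty\big(\|v_\tau\|_\infty+[Dv_\tau]_2\big)d\tau\le C\sqrt\ell .
\end{gather*}

The flow $T_\tau$ of $v_\tau$ is therefore uniformly bi-Lipschitz, and it converges in $C^2$ to a diffeomorphism $T$. By Gronwall's lemma,
\[
|DT-\mathrm{Id}|\le C\int_0^\infty|Dv_\tau|\circ T_\tau\,d\tau,\qquad|D^2T|\le C\int_0^\infty|D^2v_\tau|\circ T_\tau\,d\tau .
\]
This gives the estimates in \eqref{T}. Finally, $\p_\tau(m+f_\tau)+\di((m+f_\tau)v_\tau)=0$, so $((m+f_\tau)\circ T_\tau)\det DT_\tau=m+f$. Letting $\tau\to\infty$ gives the identity in \eqref{T}.
\end{proof}

\end{document}
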